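\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[$L^p$-Norm Bounds via Small-Set Expansion]{$L^p$-Norm Bounds for Hecke Eigenforms of Large Weight via Small-Set Expansion}
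\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalised holomorphic Hecke eigenform of weight $k$ on a compact congruence arithmetic surface. We prove that there is an absolute constant $p_0>2$ such that $\|y^{k/2}f\|_p\ll\log k$ for $2\le p\le p_0$. This establishes the weight-aspect form of the Iwaniec--Sarnak conjecture in a range of $p$; earlier unconditional bounds lose a power of $k$ for every $p>2$. The result holds for Hecke--Maa\ss{} forms of any weight, uniformly in the weight and the eigenvalue.

It is deduced from an unconditional expansion property of short averages of Hecke operators on arbitrary sets of small measure. We prove this by induction on the frequency, using a density estimate, decoupling for coadjoint orbits, and a reverse H\"older inequality for planar waves with spectrum on many concentric circles.
\end{abstract}

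\maketitle

\section{Introduction}

\subsection{$L^p$-Norm Bounds for Holomorphic Hecke Eigenforms}

The $L^p$-norms of an automorphic form with $p>2$ detect whether its mass can gather on small sets, of whatever shape. For Hecke eigenforms on a compact arithmetic surface, these norms are expected to grow more slowly than any power of the eigenvalue or the weight. We prove this for all $p$ in a fixed interval to the right of $2$.

Let $\Gamma\subset\SL_2(\R)$ be the group of norm one units of an Eichler order in an indefinite quaternion division algebra over $\Q$. Norms on $\Gamma\backslash\Hb$ are taken with respect to the hyperbolic probability measure.

\begin{theorem}\label{thm:hol}
There is an absolute constant $p_0>2$ such that every holomorphic Hecke eigenform $f$ of weight $k\ge2$ for $\Gamma$ with $\|y^{k/2}f\|_2=1$ satisfies
\[\|y^{k/2}f\|_p\ll_\Gamma\log k\qquad(2\le p\le p_0).\]
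\end{theorem}

The left-hand side is at least $1$, so this is optimal up to the logarithm. Our value of $p_0$ is close to $2$, and we have not computed it. We do not reach $p=4$, and compactness is used in an essential way (see Section \ref{sect:last}).

Theorem \ref{thm:hol} is a special case of a result for all compact congruence arithmetic surfaces. Let $B$ be a quaternion division algebra over a totally real field $F$, split at exactly one real place. Let $K_{\mathrm f}$ be a compact open subgroup of the finite adelic points of $B^\times$. Let $Y$ be the quotient of $B^\times\backslash B_{\mathbb A}^\times$ by $K_{\mathrm f}$, by the positive scalars at the split real place, and by $B_v^\times$ at the other real places $v$. Then $Y$ is a finite union of compact quotients of $G\coloneqq\SL_2(\R)$. Put $K\coloneqq\mathrm{SO}(2)$ and $X\coloneqq Y/K$, and give $X$ and $Y$ their Haar probability measures. The surfaces in Theorem \ref{thm:hol} are of the form $X$.

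Fix a finite set $\mathsf S$ of primes outside which $B$ is split and $K_{\mathrm f}$ is maximal. A \emph{Hecke eigenform of weight $k\in\Z$ and spectral parameter $t$} is a smooth function on $Y$ that transforms under $K$ by $e^{ik\theta}$, has Casimir eigenvalue $-(\frac14+t^2)$, and is an eigenfunction of the Hecke operators $T_\pp$ for $\pp\notin\mathsf S$. Holomorphic forms have $t=i(k-1)/2$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\varphi$ be a Hecke eigenform of weight $k$ and spectral parameter $t$ with $\|\varphi\|_2=1$, and put $T\coloneqq3+|k|+|t|$. Then for every measurable $E\subset X$,
\begin{equation}\label{eq:mass}
\int_E|\varphi|^2\ll_Y(\log T)^C\vol(E)^c.
\end{equation}
Moreover, $\|\varphi\|_p\ll_Y(\log T)^{C(p-2)}$ for $2\le p\le2+c$, and $\|\varphi\|_1\gg_Y(\log T)^{-C}$.
\end{theorem}

From now on, implied constants may depend on $Y$ and $\mathsf S$, but exponents do not.

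\subsection{Related Results}

\subsubsection{The Eigenvalue Aspect}

For Laplacian eigenfunctions of eigenvalue $\lambda$ on a compact surface, the general $L^p$-norm bounds are those of Sogge \cite{Sog88}. In negative curvature, the Iwaniec--Sarnak conjecture \cite[Conjecture 4]{Sar03} predicts the bound $O_\e(\lambda^\e)$. Power savings over Sogge's bounds for Hecke--Maa\ss{} forms on compact arithmetic surfaces are due to Iwaniec and Sarnak \cite{IS95} for $p=\infty$, Marshall \cite{Mar16} for $p=4$, and Hou and Huang \cite{HoH26} for $p=6$. Our starting point is the work of Humphries and Khan \cite{HK25}, who obtain the $L^4$-norm bound $O_\e(\lambda^{3/304+\e})$, and hence the exponent $\frac{3}{152}-\frac{3}{76p}$ for $2\le p\le4$. For $p$ near $2$, the case $k=0$ of Theorem \ref{thm:main} replaces this power by a logarithm.

On the modular surface, Ki \cite{Ki23} has proven the conjecture for $p\le4$ using the Fourier expansion. See also the recent work of Zhu \cite{Zhu26} on the asymptotic behaviour of the fourth moment.

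\subsubsection{The Weight Aspect}

Less is known here, even on the modular surface. Without the Hecke assumption, the $L^p$-norm on a compact set can be as large as $k^{1/2-1/p}$ \cite{HaH26}. For Hecke cusp forms of level one, Blomer, Khan, and Young \cite{BKY13} prove $\|y^{k/2}f\|_4\ll_\e k^{1/12+\e}$, which gives the exponent $\frac13(\frac12-\frac1p)$ for $2\le p\le4$. Zenz \cite{Zen23} shows that this $L^4$-norm is bounded under the generalised Riemann hypothesis. For the groups in Theorem \ref{thm:hol}, Khayutin and Steiner \cite{KS24} prove the sup-norm bound $O_\e(k^{1/4+\e})$ for newforms, which gives the exponent $\frac12(\frac12-\frac1p)$. Interpolation from such results cannot give the exponent $0$ for any $p>2$.

\subsubsection{Nonconcentration via Hecke Operators}

Bourgain and Lindenstrauss \cite{BL03} use many Hecke operators to show that a thin tube has mass bounded by a power of its measure. Their argument depends on the Diophantine geometry of the tube. Marshall \cite{Mar16} estimates amplified sums of this kind spectrally. For arbitrary sets, Brooks and Lindenstrauss \cite{BrL13} obtain a much weaker form of delocalisation on regular graphs from a single operator. The bound \eqref{eq:mass} gives a power of the measure with no hypothesis on the set.

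\subsection{Method of Proof}

\subsubsection{Reduction to Small-Set Expansion}

We normalise $T_\pp$ so that the Ramanujan conjecture bounds its cuspidal eigenvalues by $2$. Let $\mathcal C$ be the finite Galois group of the compositum of the quadratic extensions of $F$ that are unramified at all primes outside $\mathsf S$. A set of primes is \emph{balanced} if it contains equally many primes from each Frobenius class in $\mathcal C$. A \emph{Hecke average of length $M\ge2$} is an operator of one of the two kinds
\begin{equation}\label{eq:A}
A=\frac1M\sum_{\pp\in\LL}T_\pp,\qquad A=\frac1M\sum_{\pp\in\LL}(T_\pp^*T_\pp-1).
\end{equation}
Here $\LL$ is any set of primes outside $\mathsf S$ with norms in $(M,2M]$, and it is required to be balanced in the second case.

\begin{theorem}\label{thm:expansion}
There are absolute constants $\eta,C>0$ with the following property. Let $A$ be a Hecke average of length $M$, let $T\ge3$, and let $\rho\in H^1(X)$ satisfy $\|\rho\|_2\le1$ and $\|\nabla\rho\|_2\le T$. Then for every measurable $E\subset X$ with $\vol(E)\le M^{-C}$,
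\[\|A\rho\|_{L^2(E)}\ll(\log T)^CM^{-\eta}.\]
\end{theorem}

Theorem \ref{thm:main} follows on taking $\rho=|\varphi|$. Theorem \ref{thm:expansion} saves a power of $M$ as soon as $M$ exceeds a power of $\log T$. For the individual eigenvalues of $A$, even when $\LL$ contains all available primes, cancellation in this range would require a zero-free half-plane for automorphic $L$-functions.

\subsubsection{Induction on the Frequency}

The large sieve shows that at most $T^{O(\eta)}$ Hecke--Maa\ss{} forms of frequency $T$ have $A$-eigenvalue larger than $M^{-\eta}$. Thus $A\rho$ is close to a sum $\Phi$ of these exceptional forms. They may be far more numerous than any power of $M$, so they cannot be estimated one at a time.

We show instead that $\Phi$ is no more concentrated than its local quadratic mean $\GG\Phi$ over balls of radius $T^{-9/10}$, with a loss of only a constant factor. Since $A$ is a positive combination of translations, $\GG(A\rho)\le A(\GG\rho)$. As $\GG\rho$ has much smaller frequency than $\rho$, we return to the same problem at a lower frequency. After $O(\log\log T)$ steps the problem is trivial.

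\subsubsection{Waves on Many Circles}

On a small ball, $\Phi$ resembles a planar function with spectrum on many concentric circles. For one circle, the comparison with $\GG\Phi$ is the $L^4$-estimate of C\'ordoba and Fefferman \cite{Cor82,Fef73}, which rests on the fact that a rhombus is a parallelogram. For several circles, all other quadrilaterals contribute too. In Section \ref{sect:circles} we show that their contribution cancels, provided that no wave packet is unusually large. The cancellation comes from the curvature of a planar four-web, an idea that we take from Christ's work on quadrilinear integrals \cite{Chr22}. His theorem does not apply directly, because translation invariance gives our web nontrivial resonances. The removal of large wave packets and the separation of high and low frequencies follow Guth, Maldague, and Wang \cite{GMW24}.

Large wave packets are shown to be rare in Section \ref{sect:weak}, by a second induction on the frequency that applies to arbitrary vectors in an automorphic representation. We use the viewpoint of Nelson and Venkatesh \cite{NV21}, in which such a vector has local spectrum on a coadjoint orbit. To that orbit we apply $\ell^2$ decoupling \cite{BD15,GMO24}.

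\section{Automorphic Preliminaries}

\subsection{Notation}

We use the basis
\[Z_1=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Z_2=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad Z_3=\frac12\begin{pmatrix}0&1\\-1&0\end{pmatrix}\]
of the Lie algebra of $G$. The Casimir operator is $Z_1^2+Z_2^2-Z_3^2$. Put $\nabla\coloneqq(Z_1,Z_2,Z_3)$ and $\Delta\coloneqq-\sum_iZ_i^2$. On functions on $X$, the operator $\Delta$ is the hyperbolic Laplacian. Since $\dim Y=3$, we have the Sobolev inequality $\|v\|_6\ll\|v\|_{H^1}\coloneqq\|v\|_2+\|\nabla v\|_2$.

Write $L^2(Y)=\bigoplus\sigma$ as an orthogonal sum of irreducible representations of $G$ on which the Hecke operators act by scalars. We call the $\sigma$ \emph{constituents}. We write $t_\sigma$ for the spectral parameter of $\sigma$ and $A(\sigma)$ for the eigenvalue of $A$ on it. For $v\in\sigma\cap H^1$,
\begin{equation}\label{eq:grad}
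\|\nabla v\|_2^2=\left(\tfrac14+t_\sigma^2\right)\|v\|_2^2+2\|Z_3v\|_2^2\ge\left|\tfrac14+t_\sigma^2\right|\|v\|_2^2.
\end{equation}

Both operators in \eqref{eq:A} are combinations of right translations by finite adelic elements, with nonnegative coefficients of total size $O(M)$. For the second, note that $T_\pp^*T_\pp$ contains the identity with coefficient $1+1/\mathrm N\pp$. Hence $A$ commutes with $G$, satisfies $|Av|\le A|v|$, and has norm $O(M)$ on every $L^p(Y)$.

\subsection{Amplification}

The following is a variant of the amplifier of Iwaniec and Sarnak \cite{IS95}.

\begin{lemma}\label{lem:amp}
Let $v$ be an eigenfunction of all $T_\pp$ with $\pp\notin\mathsf S$, and let $M$ be sufficiently large in terms of $Y$. There is a Hecke average $A$ of length $M$ such that $|v|\ll(\log M)A|v|$ pointwise.
\end{lemma}

\begin{proof}
Each class in $\mathcal C$ contains at least $2n$ primes of norm in $(M,2M]$, where $n\gg M/\log M$. Let $\lambda(\pp)$ be the eigenvalues of $v$. If $|\lambda(\pp)|\ge\frac12$ for at least $n$ of these primes, then $n/4$ of those eigenvalues lie in one quadrant, and we use the corresponding average of the first kind. Otherwise each class contains $n$ primes with $|\lambda(\pp)|^2-1\le-\frac34$, and we use the second kind. In both cases $Av=\lambda v$ with $|\lambda|\gg1/\log M$.
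\end{proof}

\subsection{The Exceptional Spectrum}

We use the large sieve of Thorner and Zaman \cite[Theorem 1.1 and the first remark after it]{TZ21}. If $n\le3$ and $x\ge Q^{19}$, then
\begin{equation}\label{eq:sieve}
\sum_\Pi\Bigg|\sum_{\substack{\mathrm N\mathfrak n\le x\\(\mathfrak n,\mathfrak q_\Pi)=1}}a_{\mathfrak n}\lambda_\Pi(\mathfrak n)\Bigg|^2\ll_\e x^{1+\e}\sum_{\mathrm N\mathfrak n\le x}|a_{\mathfrak n}|^2.
\end{equation}
Here $\Pi$ runs over the cuspidal representations of $\GL_n(\mathbb A_F)$ with central character of finite order and analytic conductor at most $Q$, and $\mathfrak q_\Pi$ is the arithmetic conductor. The next lemma is proven by Linnik's method, as in \cite{DK00}.

\begin{lemma}\label{lem:density}
Let $0<\eta\le\frac1{10}$, and let $A$ be a Hecke average of length $M$, where $(\log T)^{2/\eta}\le M\le T$. The number of constituents with $|t_\sigma|\le T$ and $|A(\sigma)|\ge M^{-\eta}$ is $O_\eta(T^{500\eta})$.
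\end{lemma}

\begin{proof}
We may assume that $T$ is large and discard the finitely many one-dimensional constituents. Every other $\sigma$ has a cuspidal Jacquet--Langlands lift $\pi$. If $A$ is of the first kind, put $\Pi\coloneqq\pi$.

If $A$ is of the second kind, then $MA(\sigma)=\sum_{\pp\in\LL}\lambda_{\ad\pi}(\pp)$. By \cite{GJ78}, $\ad\pi$ has one of the forms $\Pi$, $\chi\boxplus\Pi$, or $\chi_1\boxplus\chi_2\boxplus\chi_3$, where $\Pi$ is cuspidal on $\GL_3$ or $\GL_2$ and the characters are nontrivial characters of $\mathcal C$. These characters sum to zero over the balanced set $\LL$, so the last form can be ignored.

In all remaining cases $MA(\sigma)=\sum_{\pp\in\LL}\lambda_\Pi(\pp)$, and $\Pi$ has analytic conductor $O(T^3)$. Each $\Pi$ arises from $O(1)$ constituents. Indeed, $\ad\pi$ determines $\pi$ up to a twist \cite[Theorem 4.1.2]{Ram00}, and since the level is fixed, the number of possible twists and the multiplicity of $\pi$ are bounded.

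Let $j$ be the least integer with $M^j\ge T^{60}$. Then $M^j\le T^{61}$ and $2j\le M^\eta$. Distribute the primes of $\LL$ independently and uniformly among $j$ blocks. Since $\lambda_\Pi(\pp)\ll M^{7/32}$ by \cite{BB11}, the sum of $\lambda_\Pi(\pp)$ over a block has variance $O(M^{23/16}/j)$. Its mean has modulus at least $M^{1-\eta}/j$. By Chebyshev's inequality, all $j$ block sums have modulus at least $M^{1-2\eta}$, except with probability $O(j^2M^{-9/16+2\eta})\le\frac12$. Some partition therefore has this property for half of the $\Pi$ being counted.

The product of the block sums is a sum of $\lambda_\Pi(\mathfrak n)$ over distinct squarefree ideals of norm at most $x\coloneqq(2M)^j\le M^{j(1+\eta)}$. By \eqref{eq:sieve}, the number of $\Pi$ is
\[\ll_\eta x^{2+\eta}M^{-2j(1-2\eta)}\le M^{8\eta j}\le T^{500\eta}.\qedhere\]
\end{proof}

\section{Nonconcentration for Arbitrary Vectors via Decoupling}\label{sect:weak}

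The result of this section concerns only sets whose measure is a fixed power of the frequency, but it applies to all vectors.

\begin{proposition}\label{prop:weak}
For each $\alpha>0$ there is some $\beta\in(0,1)$ with the following property. If $T\ge1$ and $v$ lies in a constituent, with $\|v\|_2\le1$ and $\|\nabla v\|_2\le T$, then $\|v\|_{L^2(E)}\ll_\alpha T^{-\beta}$ for all measurable $E\subset Y$ with $\vol(E)\le T^{-\alpha}$.
\end{proposition}

Let $\mathrm P(\alpha)$ denote this assertion for a given $\alpha$. The Sobolev inequality gives $\mathrm P(4)$. We shall show that $\mathrm P(\alpha)$ implies $\mathrm P(19\alpha/20)$.

\subsection{Bounds via Amplification}

The Hecke operators allow us to replace the frequency of $v$ by that of $|v|$.

\begin{lemma}\label{lem:GN}
Assume $\mathrm P(\alpha)$. For all $p>2$ sufficiently close to $2$ and all $v\in H^1(Y)$ lying in a constituent,
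\[\|v\|_p\ll\|v\|_2^{1-\vartheta}\,\big\||v|\big\|_{H^1}^{\vartheta},\qquad\vartheta\coloneqq\alpha\left(\frac12-\frac1p\right).\]
\end{lemma}

\begin{proof}
Normalise $\|v\|_2=1$, and put $\rho\coloneqq|v|$ and $T\coloneqq\|\rho\|_{H^1}$. By the Sobolev inequality we may assume that $T$ is large. Take $M\coloneqq T^{\beta/4}$ and $\eta\coloneqq\beta/4000$, and let $A$ be given by Lemma \ref{lem:amp}.

Decompose $\rho$ along the constituents. Each component has $L^2$-norm at most $1$ and gradient of $L^2$-norm at most $T$. By \eqref{eq:grad}, those with $|t_\sigma|>T^2$ have total norm $O(1/T)$. Among the others, we apply $\mathrm P(\alpha)$ to each one with $|A(\sigma)|\ge M^{-\eta}$. For $\vol(E)\le T^{-\alpha}$, Lemma \ref{lem:density} gives
\[\|A\rho\|_{L^2(E)}\ll MT^{-1}+M^{-\eta}+MT^{1000\eta-\beta}.\]
Hence $\|v\|_{L^2(E)}\ll T^{-\beta'}$ for some $\beta'>0$ depending only on $\alpha$.

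Take $E\coloneqq\{|v|>T^{\alpha/2}\}$. Interpolation with $\|v\|_6\ll T$ shows that $\|v\|_{L^p(E)}\ll1$ for $p$ close to $2$. The $L^p$-norm on the complement of $E$ is at most $T^\vartheta$.
\end{proof}

\subsection{Decoupling for Coadjoint Orbits}

We identify the dual of the Lie algebra with $\R^3$. The group $G$ acts on it by Lorentz transformations of $Q(\xi)\coloneqq\xi_1^2+\xi_2^2-\xi_3^2$. We write $m(D)$ for the Fourier multiplier with symbol $m$.

\begin{lemma}\label{lem:boost}
Let $0<\delta\ll1$, and let $S\subset\R^3$ be a convex set on which $|\xi|\ll1$ and $Q(\xi)\ll\delta$. There is some $g\in G$, acting with norm $O(\delta^{-1/2})$, such that $|g\xi|\ll\delta^{1/2}$ on $S$.
\end{lemma}

\begin{proof}
Let $\xi^0\in\overline S$ have maximal length $s$; we may assume $s\ge\delta^{1/2}$. Put $\xi_\pm\coloneqq\xi_1\pm\xi_3$, so that $Q=\xi_+\xi_-+\xi_2^2$. After a rotation, $\xi_2^0=0$ and $|\xi_+^0|\ge s$, and so $\xi_-^0\ll\delta/s$. For $\xi\in S$, evaluating $Q$ at the midpoint of $\xi$ and $\xi^0$ gives $\xi_+^0\xi_-+\xi_-^0\xi_+\ll\delta$. Thus $\xi_-\ll\delta/s$ and $\xi_2^2\ll\delta$. Take the element that multiplies $\xi_\pm$ by $(\delta^{1/2}/s)^{\pm1}$.
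\end{proof}

\begin{theorem}[{Guth--Maldague--Oh \cite[Theorem 1.2]{GMO24}}]\label{thm:GMO}
Fix a smooth function $\phi:\R^2\to\R$ and $\e>0$. For $0<\delta<1$, there are parallelograms $P\subset[0,1]^2$ with $\sum_P1_P\ll\delta^{-\e}$, on each of which $\phi$ is within $O(\delta)$ of a tangent affine function, and symbols $0\le m_P\le1$ supported in $2P\times\R$, such that
\[\|h\|_p^2\ll\delta^{-\e}\sum_P\|m_P(D)h\|_p^2\qquad(2\le p\le4)\]
whenever $\widehat h$ is supported in the $\delta$-neighbourhood of the graph of $\phi$ over $[0,1]^2$.
\end{theorem}

We need a version that is uniform over all level sets of $Q$.

\begin{lemma}\label{lem:dec}
Let $0<\delta<1$, $\tau\in\R$, and $\Sigma\coloneqq\{|\xi|\le1:|Q(\xi)-\tau|\le\delta\}$. There is a family of convex sets $S$, indexed by a measure space, with symbols $m_S$ supported in $S$, such that:
\begin{enumerate}
\item $|\xi|\ll1$ and $Q(\xi)-\tau\ll\delta$ on each $S$;
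\item $\int|m_S(\xi)|^2\,dS\ll\delta^{-\e}$ for all $\xi$;
\item $\|h\|_p^2\ll\delta^{-\e}\int\|m_S(D)h\|_p^2\,dS$ for $2\le p\le4$ and all $h\in L^2(\R^3)$ with spectrum in $\Sigma$.
\end{enumerate}
The implied constants depend only on $\e$.
\end{lemma}

\begin{proof}
If $\delta\gg1$, a single set suffices. Suppose first that $\tau\in\{0,\pm1\}$, and replace the unit ball by a fixed compact set that omits the origin. A partition of unity reduces us to a small patch of the quadric, which is a graph over a coordinate plane. Apply Theorem \ref{thm:GMO} to a slightly larger patch.

Over each $P$, the graph is within $O(\delta)$ of a planar parallelogram on which $Q-\tau\ll\delta$. Since $Q$ is a quadratic polynomial, the same bound holds on the double of this parallelogram. An $O(\delta)$-neighbourhood $S$ of the double therefore satisfies (1) and contains the part of the thickened patch over $2P$. Restrict $m_P$ to that part. Now apply the decoupling inequality to the transforms of $h$ by all $g$ in a small neighbourhood of the identity, and average over $g$. The map sending $g$ to the projection of $g\xi$ to the coordinate plane is a submersion. The average of $\sum_P|m_P(g\xi)|^2$ is thus $O(\sum_P\operatorname{area}(2P))=O(\delta^{-\e})$, which gives (2).

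The case $\tau=0$ of the lemma follows by rescaling $O(\log(2/\delta))$ dyadic shells and using the ball $|\xi|\le\delta^{1/2}$ as one further set. This also covers $|\tau|\le\delta$.

Finally, let $\delta<|\tau|\le2$; for larger $|\tau|$ the set $\Sigma$ is empty. First apply the case just proven to the set where $|Q|\le2|\tau|$. By Lemma \ref{lem:boost}, a Lorentz transformation followed by dilation by $|\tau|^{-1/2}$ moves each resulting convex set into a bounded ball. There we apply the first case, with $\pm1$ and $\delta/|\tau|$ in place of $\tau$ and $\delta$. We then undo the transformation, intersect the convex sets from the two steps, and multiply the symbols.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weak}}

\begin{proof}
Assume $\mathrm P(\alpha)$, and let $v\in\sigma$ be as in the proposition. Put
\[T_1\coloneqq T^{11/10},\qquad L\coloneqq T^{1/2},\qquad\delta\coloneqq T^{-2/5}.\]
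Projecting $v$ to the spectral subspace $\Delta\le T_1^2$ changes it by $O(T^{-1/10})$ in $L^2$. We may thus assume that $v$ is smooth and that $\|Z_iZ_jv\|_2\ll T_1^2$. Fix $\chi\in C_c^\infty(\R^3)$ equal to $1$ on the unit ball, and define
\[h(x,y)\coloneqq\chi(x/L)\,v\big(y\exp(x\cdot Z/T_1)\big)\]
on $\R^3\times Y$, with the measure $L^{-3}dx\,dy$. Fourier transforms are taken in $x$, and the $Z_i$ act in $y$.

On the support of $h$, both the differential of $\exp$ and the adjoint action differ from the identity by $O(L/T_1)=O(1/L)$. Put $e_i\coloneqq T_1^{-1}Z_ih-\partial_{x_i}h$ and $\tau\coloneqq(\frac14+t_\sigma^2)/T_1^2$. The chain rule and the Casimir equation then give
\[\|e_i\|_2\ll L^{-1},\qquad\|\partial_{x_i}h\|_2\ll T^{-1/10},\qquad\|(Q(D)-\tau)h\|_2\ll L^{-1}.\]
Hence $h_0\coloneqq1_\Sigma(D)h$ satisfies $\|h-h_0\|_2\ll T^{-1/10}$. Let $h_S$ and $e_{i,S}$ be the images of $h$ and $e_i$ under $(1_\Sigma m_S)(D)$, and put
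\[n_S\coloneqq\|h_S\|_2+L\sum_i\|e_{i,S}\|_2.\]
By Plancherel's theorem and Lemma \ref{lem:dec} (2), $\int n_S^2\,dS\ll T^\e$.

For every $x$, the function $h_S(x,\cdot)$ is a smooth vector in $\sigma$. Let $n(x)$ be its $L^2(Y)$-norm. As $Z_i$ is skew-adjoint, $|\partial_{x_i}n(x)|\le\|e_{i,S}(x,\cdot)\|_2$. The Sobolev inequality on $\R^3$ therefore gives
\begin{equation}\label{eq:nq}
\|n\|_q\ll n_S\qquad(2\le q\le6).
\end{equation}

Fix $\xi_S\in S$. By the parallelogram law, $Q\ll\delta$ on $S-\xi_S$. Let $g$ be given by Lemma \ref{lem:boost} for this set, and let $Z'$ be any of the vectors $\mathrm{Ad}(g^{-1})Z_i$. Then $|Z'|\ll\delta^{-1/2}$ and $(\xi-\xi_S)(Z')\ll\delta^{1/2}$ on $S$. Almost everywhere, $\big|Z'|h_S|\big|\le|(Z'-iT_1\xi_S(Z'))h_S|$. Hence
\[\big\|Z'|h_S|\big\|_2\ll T_1\big(\delta^{1/2}+\delta^{-1/2}L^{-1}\big)n_S\ll T^{9/10}n_S.\]
Apply Lemma \ref{lem:GN} to the right translate of $h_S(x,\cdot)$ by $g$, and then use H\"older's inequality in $x$ with $\frac1p=\frac{1-\vartheta}q+\frac\vartheta2$. If $p$ is close enough to $2$ in terms of $\alpha$, then $q\le6$, and \eqref{eq:nq} gives $\|h_S\|_p\ll T^{9\vartheta/10}n_S$.

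We apply Lemma \ref{lem:dec} (3) for each $y$ and then Minkowski's inequality, obtaining $\|h_0\|_p\ll T^{9\vartheta/10+\e}$. Integration over the set of $(x,y)$ with $|x|\le L$ and $y\exp(x\cdot Z/T_1)\in E$ yields
\[\|v\|_{L^2(E)}\ll T^{-1/10}+\vol(E)^{\frac12-\frac1p}T^{\frac{9\vartheta}{10}+\e}.\]
With $\e=\vartheta/40$, this proves $\mathrm P(19\alpha/20)$.
\end{proof}

\section{$L^4$-Norm Bounds for Waves on Many Circles}\label{sect:circles}

This section is purely Euclidean, and its constants are absolute. Let $\T\coloneqq\R/2\pi\Z$ and $\omega_\theta\coloneqq(\cos\theta,\sin\theta)$. For $1\le r\le2$, put
\[\Es_ra(x)\coloneqq\int_\T a(\theta)e^{ir\omega_\theta\cdot x}\,d\theta\qquad(x\in\R^2).\]
Let $R$ be a large even integer. Fix a real $\chi\in C_c^\infty((-2\pi,2\pi))$ with $\sum_{\nu\in\Z}\chi(\cdot-2\pi\nu)^2=1$. The periodisations of
\[\psi_{\nu,m}(\theta)\coloneqq(R/4\pi)^{1/2}\chi(R\theta-2\pi\nu)e^{imR\theta/2}\qquad(\nu\in\Z/R\Z,\ m\in\Z)\]
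form a Parseval frame for $L^2(\T)$. We call $a\in C^\infty(\T)$ \emph{flat} if
\[\left|\int_\R a(\theta)\psi(\theta)e^{i\lambda\theta}\,d\theta\right|\le R^{-5/2}\|\psi''\|_\infty\]
for all $\lambda\in\R$ and all $\psi\in C^2(\R)$ supported in an interval of length $4\pi/R$. Two integrations by parts show that any finite sum $\sum c_{\nu,m}\psi_{\nu,m}$ with $|c_{\nu,m}|\le1$ is a bounded multiple of a flat function.

Fix a smooth real radial function $w_0$ supported in the unit disc with $\int w_0^2=1$, and put $w_R(x)\coloneqq R^{-2}w_0(x/R)^2$. We write $\Eb$ for the average over $|x|\le R^2$.

\begin{proposition}\label{prop:circles}
There is a constant $c_0>0$ with the following property. Let $\Phi=\sum_{j=1}^Ju_j$, where $u_j=\Es_{r_j}a_j$, each $a_j$ is flat, and $1\le r_j\le2$. Then on the disc $|x|\le R^2$,
\[|\Phi|^4*w_R\ll\big(|\Phi|^2*w_R\big)^2+\mathcal R\]
for some function $\mathcal R\ge0$ with $\Eb\mathcal R\ll J^4R^{-c_0}$.
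\end{proposition}

The essential point is that the coefficient of the main term depends on neither $J$ nor $R$. The proof is given in Section \ref{sect:circlesproof}, after four lemmata.

\subsection{Bounds for One and Two Circles}

Fix a Schwartz function $\Psi$ with compact spectrum and $\Psi\ge1$ on $|x|\le3$. Put $\widetilde u(x)\coloneqq\Psi(x/R^2)u(x)$.

\begin{lemma}\label{lem:one}
Let $a$ be flat. For each $x$, the function $a(\theta)e^{ir\omega_\theta\cdot x}$ is $O((1+|x|/R^2)^2)$ times a flat function. Let $\psi$ be supported in an arc of length $s\ge1/R$, with $\psi^{(j)}\ll R^j$ for $j\le2$. Then $u\coloneqq\Es_r(a\psi)$ satisfies
\[u(x)\ll sR^{1/2}(1+|x|/R^2)^2,\qquad R^{-4}\int_{\R^2}|\widetilde u|^4\ll s^2.\]
\end{lemma}

\begin{proof}
On an interval of length $4\pi/R$, the phase $r\omega_\theta\cdot x$ is an affine function plus a remainder with first derivative $O(|x|/R)$ and second derivative $O(|x|)$. This gives the first claim. The partition of unity $\chi(R\theta-2\pi\nu)^2$ then splits $u$ into $O(sR)$ pieces $u_\nu\ll R^{-1/2}(1+|x|/R^2)^2$, which gives the pointwise bound. Each $\widetilde u_\nu$ has spectrum within $O(R^{-2})$ of an arc of length $O(1/R)$. The last claim thus follows from the C\'ordoba--Fefferman inequality $\|\sum\widetilde u_\nu\|_4\ll\|(\sum|\widetilde u_\nu|^2)^{1/2}\|_4$ \cite{Cor82,Fef73}.
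\end{proof}

\begin{lemma}\label{lem:two}
Let $1/R\le\kappa\le1$. Let $\mathsf k$ be supported in $|x|\le2R$, with $\|\mathsf k\|_1\ll1$, $\int\mathsf k=0$, and $\widehat{\mathsf k}(\xi)\ll\kappa/|\xi|$. Then
\[\Eb|\mathsf k*(u_1\overline{u_2})|^2\ll\kappa^{1/2}\]
for any $u_1,u_2$ as in Proposition \ref{prop:circles}, not necessarily distinct.
\end{lemma}

\begin{proof}
The weight $\Psi(x/R^2)$ varies by $O(1/R)$ over distances $O(R)$. By Lemma \ref{lem:one}, we may therefore move it inside the convolution at a cost of $O(R^{-2})$, and then apply Plancherel's theorem.

Consider the frequencies $|\xi|\asymp s$ of $\widetilde u_1\overline{\widetilde u_2}$, where $s\ll1$, and put $s'\coloneqq\max\{s,1/R\}$. Divide both circles smoothly into arcs of length $\asymp s'$. Only $O(1/s')$ pairs of nearby arcs contribute. For a pair near the angle $\theta$, the product has spectrum in the strip
\[\xi\cdot\omega_\theta=r_1-r_2+O(s'^2).\]
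Given $\xi$ with $|\xi|\asymp s$, this condition confines $\theta$ to $O(1)$ arcs of length $O(s's^{-1/2})$. The strips therefore overlap $O(s^{-1/2})$ times. By Lemma \ref{lem:one}, each product has squared $L^2$-norm $O(s'^2)$ for the measure $R^{-4}dx$. The frequencies $|\xi|\asymp s$ thus carry squared norm $O(s's^{-1/2})$. Finally, $\widehat{\mathsf k}(\xi)\ll\min\{Rs,1,\kappa/s\}$, and summation over dyadic $s$ completes the proof.
\end{proof}

\subsection{Degenerate Quadrilaterals}

For $r\in[1,2]^4$ and $\theta\in\T^4$, put $\xi_i\coloneqq r_i\omega_{\theta_i}$ and $s_{ij}\coloneqq\sin(\theta_j-\theta_i)$. We always label the radii so that $|r_1-r_2|=\max_{i,j}|r_i-r_j|$. Define
\[\mu\coloneqq\left(\log\left|\frac{s_{24}}{s_{14}}\right|,\ \log\left|\frac{s_{13}}{s_{23}}\right|\right),\qquad\partial\coloneqq\frac{\partial}{\partial\theta_2}+\frac{r_2s_{42}}{r_3s_{34}}\frac{\partial}{\partial\theta_3}+\frac{r_2s_{23}}{r_4s_{34}}\frac{\partial}{\partial\theta_4}.\]
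Thus $\partial$ is differentiation in $\theta_2$ with $\theta_1$ and $\sum\xi_i$ held fixed. Put
\[\WW\coloneqq\Big(\prod_{i<j}r_ir_js_{ij}\Big)^{10}\det(\partial^2\mu,\partial^3\mu).\]
This is a polynomial in the $r_i$, $\cos\theta_i$, and $\sin\theta_i$, and it is divisible by each $s_{ij}$. Let $\mathcal Z(r,\kappa,\delta)$ be the set of $\theta\in\T^4$ for which
\[\Big|\sum_i\xi_i\Big|\le\delta,\qquad|\WW|\le\delta,\qquad|\xi_i+\xi_j|\ge\kappa\quad(i\ne j).\]

\begin{lemma}\label{lem:degenerate}
There is a constant $C_1\ge1$ such that for all small $\kappa>0$ and all $r$, each of the maps $\theta\mapsto\theta_j-\theta_1$ sends $\mathcal Z(r,\kappa,\kappa^{C_1})$ into a union of $O(1)$ arcs of length $O(\kappa)$.
\end{lemma}

\begin{proof}
We first show that $\mathcal Z(r,\kappa,0)\cap\{\theta_1=0\}$ is finite. If not, this semialgebraic set contains a nonconstant analytic arc lying on an irreducible algebraic curve. No difference $\theta_i-\theta_j$ with $i\ne j$ is constant on the arc. Indeed, it determines the nonzero length $|\xi_i+\xi_j|$, and hence determines the quadrilateral up to finitely many choices.

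If all the radii are equal, then $\sum\xi_i=0$ forces some $\xi_i+\xi_j$ to vanish. Hence $r_1\ne r_2$. At least one of the equations $r_1+r_3=r_2+r_4$ and $r_2+r_3=r_1+r_4$ therefore fails. We assume that the first fails; the other case is treated by interchanging the indices $1$ and $2$ below.

On the arc, the Wronskian of $\partial^2\mu_1$ and $\partial^2\mu_2$ vanishes. By analyticity, $b_1\mu_1+b_2\mu_2$ is an affine function of $\theta_2-\theta_1$ for some $(b_1,b_2)\ne(0,0)$. Put $z_j\coloneqq e^{i\theta_j}$, so that $\sum r_jz_j=\sum r_j/z_j=0$. On the smooth projective model of the complex curve, we obtain an identity of meromorphic differentials
\begin{equation}\label{eq:dlog}
b_1\,d\log\frac{s_{24}}{s_{14}}+b_2\,d\log\frac{s_{13}}{s_{23}}=b_0\,d\log\frac{z_2}{z_1}.
\end{equation}
The nonconstant function $z_3/z_1$ takes the value $1$ at some point. There, with $z_1=1$,
\[r_2z_2+r_4z_4=-(r_1+r_3)=\frac{r_2}{z_2}+\frac{r_4}{z_4}.\]
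If one of $z_2,z_4$ had a pole, then so would the other, and the right-hand side would vanish. Zeros are excluded in the same way. If $s_{24}$ vanished at this point, then $z_2=\pm z_4$, and multiplying the two equations would give $r_1+r_3=|r_2\pm r_4|$, which is false. Subtracting the equations gives $r_2s_{23}=r_4s_{14}$. If either of these vanished, then $z_2,z_4\in\{\pm1\}$, and again $s_{24}=0$.

Of the functions in \eqref{eq:dlog}, only $s_{13}$ therefore has a zero or a pole at this point. Taking residues gives $b_2=0$. The same argument at a point where $z_4/z_2=1$ gives $b_1=0$. This contradiction proves the finiteness.

Let $\delta(\kappa)$ be the infimum of $1$ and of those $\delta$ for which, for some $r$ and $j$, the image of $\mathcal Z(r,\kappa,\delta)$ under $\theta_j-\theta_1$ contains an arc with chord length $\kappa$. If $\delta(\kappa)$ were zero, then by compactness the image of some $\mathcal Z(r,\kappa,0)$ would contain an arc. Thus $\delta(\kappa)$ is a positive semialgebraic function of $\kappa$, and so it exceeds $\kappa^{C_1}$ near $0$ for some $C_1$. The images belong to one semialgebraic family, so they have $O(1)$ connected components. See \cite{BCR98} for these standard facts.
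\end{proof}

\subsection{Cancellation for Nondegenerate Quadrilaterals}

Put $N\coloneqq R^{1/10}$ and $\ell\coloneqq N/R$. Let $\varpi_\ell\coloneqq\ell^{-1}\varpi(\cdot/\ell)$, where $\varpi\ge0$ is a fixed smooth function supported in $[-1,1]$ with integral $1$. For four waves $u_i=\Es_{r_i}a_i$ with $a_i$ flat, put $u_{i,\theta}\coloneqq\Es_{r_i}(a_i\varpi_\ell(\cdot-\theta))$.

\begin{lemma}\label{lem:web}
Let $0<\delta<1$, and let $\Theta$ be the set of $\theta\in\T^4$ with $|\sum\xi_i|\le100\ell$ and $|\WW|\ge\delta$. Then
\[\Eb\int_\Theta\Big|w_R*\prod_{i=1}^4u_{i,\theta_i}\Big|\,d\theta\ll\delta^{-O(1)}N^{-1/196}.\]
\end{lemma}

\begin{proof}
On $\Theta$ we have $|s_{ij}|\gg\delta$ for $i\ne j$. We use the coordinates $\theta_1$, $d\coloneqq\theta_2-\theta_1$, and $\zeta$, where $\zeta\in\R^2$ is the rotation of $\sum\xi_i$ through $-\theta_1$. This change of variables is injective once the sign of $s_{34}$ is fixed, and its Jacobian is $r_3r_4|s_{34}|$. In particular, $\Theta$ has measure $O(\ell^2/\delta)$. For a fixed $\zeta$ and a fixed sign, $\mu$ and $\WW$ depend only on $d$, and $\partial$ is differentiation in $d$.

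\emph{Step 1: Reduction to functions of one variable.} Fix $\chi_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $|x|\le R^2$, put
\[V_i(t)\coloneqq\ell^{1/2}\chi_0(t)\,u_{i,\theta_i}\big(x+Rt\,\omega_{\theta_i+\pi/2}\big).\]
This depends on $x$ and $\theta_i$, but not on the other angles. Lemma \ref{lem:one} gives
\begin{equation}\label{eq:V}
V_i\ll N^{1/2},\qquad\Eb\|V_i\|_4^4\ll1,\qquad\widehat{V_i}(\xi)\ll N^{-1/2}(1+|\xi|/N)^{-9}.
\end{equation}
For the last bound, note that $\widehat{V_i}(\xi)$ is $\ell^{-1/2}$ times the integral over $\phi$ of $a_i(\phi)e^{ir_i\omega_\phi\cdot x}$ against
\[\varpi\left(\frac{\phi-\theta_i}{\ell}\right)\widehat{\chi_0}\big(\xi-r_iR\sin(\phi-\theta_i)\big),\]
and apply flatness on each arc of length $4\pi/R$. In particular, $\|V_i\|_2\ll1$.

Put $L_iz\coloneqq\omega_{\theta_i+\pi/2}\cdot z$. For $|z|\le1$,
\[\ell^{1/2}u_{i,\theta_i}(x+Rz)=e^{ir_iR\omega_{\theta_i}\cdot z}V_i(L_iz)+O(N^{5/2}/R).\]
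This follows from the pointwise bound in Lemma \ref{lem:one}, since the omitted phase $r_iR(\omega_{\theta_i}\cdot z)(\cos(\phi-\theta_i)-1)$ has $j$th derivative $O(R\ell^2R^j)$ for $j\le2$. Expanding $w_0^2$ as a Fourier integral, we obtain
\begin{equation}\label{eq:Lambda}
\ell^2\Big|w_R*\prod_iu_{i,\theta_i}(x)\Big|\ll\Lambda+\frac{N^4}R,\qquad\Lambda\coloneqq\sup_{\lambda\in\R^2}\Big|\int_{\R^2}e^{i\lambda\cdot z}\prod_{i=1}^4V_i(L_iz)\,dz\Big|.
\end{equation}

\emph{Step 2: The Cauchy--Schwarz inequality.} Define
\[\mathcal A_i(h,\xi)\coloneqq\int_\R V_i(t+h)\overline{V_i(t)}e^{-i\xi t}\,dt,\qquad P_i(h,\xi)\coloneqq N|\mathcal A_i(h,N\xi)|^2.\]
These vanish for $|h|\ge4$. By \eqref{eq:V} and Plancherel's theorem in either variable,
\begin{equation}\label{eq:P}
P_i\ll N,\qquad\int P_i\,d\xi\ll\|V_i\|_4^4,\qquad\int P_i\,dh\ll(1+|\xi|)^{-2}.
\end{equation}
In particular, $\|\mathcal A_i\|_2\ll1$. In \eqref{eq:Lambda}, integrate first in the direction $\omega_{\theta_4}$, along which $L_4$ is constant, and remove $V_4$ by the Cauchy--Schwarz inequality. Since $L_i\omega_{\theta_4}=s_{i4}$ and $s_{23}L_1+s_{31}L_2+s_{12}L_3=0$, Fourier inversion gives
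\begin{align*}
\Lambda^2&\ll\int_\R\Big|\int_{\R^2}\prod_{i=1}^3V_i(L_iz+s_{i4}h)\overline{V_i(L_iz)}\,dz\Big|\,dh\\
&\ll\iint\big|\mathcal A_1(s_{14}h,s_{23}\xi)\,\mathcal A_2(s_{24}h,s_{31}\xi)\,\mathcal A_3(s_{34}h,s_{12}\xi)\big|\,dh\,d\xi.
\end{align*}
A second application removes $\mathcal A_3$, so that
\[\Lambda^4\ll\delta^{-2}N^{-1}\iint P_1(s_{14}h,s_{23}\xi)\,P_2(s_{24}h,s_{31}\xi)\,dh\,d\xi.\]

Let $\gamma\coloneqq N^{-1/49}$. Restrict $P_1$ and $P_2$ to the region where both of their arguments have modulus in $[\gamma,1/\gamma]$. By \eqref{eq:P}, the cost is $O(\delta^{-4}\gamma(1+\|V_1\|_4^4+\|V_2\|_4^4))$, which has mean $O(\delta^{-4}\gamma)$ over $x$. For $q\in\R^2$, let $p_i(\theta_i,q)$ be the sum of the restricted $P_i$ over the four points $(\pm e^{q_1},\pm e^{q_2})$. Then $p_i\ll N$ and $\int p_i\,dq\ll\gamma^{-2}$. The remaining part of the bound for $\Lambda^4$ is
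\begin{equation}\label{eq:remaining}
\ll\delta^{-4}\gamma^{-2}N^{-1}\int_{\R^2}p_1(\theta_1,q)\,p_2(\theta_1+d,q+\mu)\,dq.
\end{equation}

\emph{Step 3: Averaging over quadrilaterals.} Fix $x$, $\zeta$, and the sign of $s_{34}$. Let $\mathcal I$ be the corresponding set of values of $d$ occurring in $\Theta$. On $\mathcal I$ we have $|\det(\mu'',\mu''')|\gg\delta$ and $\mu'',\mu'''\ll\delta^{-O(1)}$. Given $\lambda\in\R^2$, semialgebraicity allows us to split $\mathcal I$ into $O(1)$ intervals, on each of which one of $|\lambda\cdot\mu''|$ and $|\lambda\cdot\mu'''|$ is $\gg\delta^{O(1)}|\lambda|$. By van der Corput's lemma,
\[\int_{\mathcal I}e^{i(nd+\lambda\cdot\mu(d))}\,\mathrm dd\ll\delta^{-O(1)}(1+|\lambda|)^{-1/3}\]
uniformly in $n\in\Z$.

Now integrate the integral in \eqref{eq:remaining} over $\theta_1\in\T$ and $d\in\mathcal I$, and apply Plancherel's theorem on $\T\times\R^2$. For $|\lambda|\le N^{3/7}$ we use $\int p_i\,dq\ll\gamma^{-2}$, obtaining $O(\gamma^{-4}N^{6/7})$. For larger $|\lambda|$ we use the decay above and $\|p_i\|_2^2\ll\gamma^{-2}N$, obtaining $O(\delta^{-O(1)}\gamma^{-2}N^{6/7})$. Integrating over $|\zeta|\le100\ell$, we conclude that
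\[\Eb\int_\Theta\Lambda^4\,d\theta\ll\ell^2\delta^{-O(1)}\big(\gamma+\gamma^{-6}N^{-1/7}\big)\ll\ell^2\delta^{-O(1)}N^{-1/49}.\]
The lemma follows from H\"older's inequality and \eqref{eq:Lambda}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:circles}}\label{sect:circlesproof}

\begin{proof}
The conjugate of $\Es_ra$ is $\Es_r(\overline{a(\cdot+\pi)})$, so by taking real and imaginary parts we may assume that $\Phi$ is real. Let $\kappa\coloneqq R^{-c_1}$ and $\delta\coloneqq\kappa^{C_1}$. Here $c_1\in(0,\frac1{10})$ is so small that $\delta\ge100\ell$ and the bound in Lemma \ref{lem:web} is $O(\kappa)$.

Choose a nonnegative smooth partition of unity $\chi_I$ on $\T$ at scale $\kappa$ such that $\chi_I$ and $\chi_I*\varpi_\ell$ are supported in an arc $I$ of length $\kappa$. Put
\begin{equation}\label{eq:ujI}
u_{j,I}\coloneqq\Es_{r_j}\big(a_j(\chi_I*\varpi_\ell)\big)=\int_\T\chi_I(\theta)u_{j,\theta}\,d\theta.
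\end{equation}
Multiplying the functions $\chi_I*\varpi_\ell$ by a similar partition of unity in the radius gives symbols $m_b$ supported in boundedly overlapping boxes $b$ of diameter at most $4\kappa$. Then $\Phi=\sum_b\Phi_b$ with $\Phi_b\coloneqq m_b(D)\Phi$. We expand $\Phi^4$ as a sum over quadruples of boxes. A quadruple is \emph{diagonal} if it can be divided into two pairs such that the centres in each pair have sum of length at most $20\kappa$.

\emph{The diagonal terms.} Their sum is $O((\sum_b|\Phi_b|^2)^2)$. Suppose that $\sum|c_b|^2=1$ and $m=\sum c_bm_b$. Applying Plancherel's theorem to the derivatives of $m$ gives $\int|\check m(x)|^2(1+\kappa|x|)^{100}\,dx\ll\kappa^2$. By duality and the Cauchy--Schwarz inequality, we deduce that for $|x|\le2R^2$,
\[\sum_b|\Phi_b|^2\ll|\Phi|^2*\mathsf k_0+J^2R^{-1}.\]
Here $\mathsf k_0$ is the multiple of $\kappa^2(1+\kappa|x|)^{-100}1_{|x|\le R}$ with integral $1$, and the tail was bounded by Lemma \ref{lem:one}. For $|x'|\le R$, the kernel $\mathsf k_0(\cdot-x')-w_R$ satisfies the hypotheses of Lemma \ref{lem:two}. Hence
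\[\Eb\big|(|\Phi|^2*\mathsf k_0)(x-x')-(|\Phi|^2*w_R)(x)\big|^2\ll J^4\kappa^{1/2}.\]
The convolution of the diagonal terms with $w_R$ is thus $O((|\Phi|^2*w_R)^2)$, up to an error of mean $O(J^4\kappa^{1/2})$.

\emph{The remaining terms.} Expand each $\Phi_b$ over $j$, and fix one of the $J^4$ quadruples of waves. Call these waves $u_1,\dots,u_4$, labelled as in Lemma \ref{lem:degenerate}. We obtain a sum of products $\prod_iu_{i,I_i}$ with coefficients in $[0,1]$. If a coefficient is nonzero, then every $\theta\in\prod_iI_i$ with $|\sum\xi_i|\le\kappa$ satisfies $|\xi_i+\xi_j|\ge\kappa$ for all $i\ne j$.

By Lemma \ref{lem:degenerate}, only $O(1/\kappa)$ of the sets $\prod_iI_i$ meet $\mathcal Z(r,\kappa,\delta)$. By H\"older's inequality and Lemma \ref{lem:one}, each of them contributes $O(\kappa^2)$ in the mean.

For the others, we insert \eqref{eq:ujI}. The product $\prod_iu_{i,\theta_i}$ has spectrum within $8\ell$ of $\sum\xi_i$. If $|\sum\xi_i|>100\ell$, its convolution with $w_R$ is $O(R^{-10})$, by Lemma \ref{lem:one} and the rapid decay of $\widehat{w_R}$ beyond $1/R$. All remaining $\theta$ lie in $\Theta$, and by Lemma \ref{lem:web} they contribute $O(\kappa)$ in total.

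The nondiagonal terms therefore contribute an error of mean $O(J^4\kappa)$, and we may take $c_0=c_1/2$.
\end{proof}

\section{Small-Set Expansion via Induction on the Frequency}

\subsection{Comparison with the Local Quadratic Mean}

Fix $0<\varsigma\le1$. For a function $h$ on any probability space, put
\[\|h\|_*\coloneqq\inf_{h=h_1+h_2}\big(\|h_1\|_2+\varsigma\|h_2\|_4\big).\]
This norm is at most $\|h\|_2$ and is monotone in $|h|$. Taking conditional expectations shows that it depends only on the distribution of $|h|$. By H\"older's inequality,
\begin{equation}\label{eq:starE}
\|h\|_{L^2(E)}\le\|h\|_*\quad\text{if }\vol(E)\le\varsigma^4.
\end{equation}

Let $U$ be large, and let $R\asymp U^{1/10}$ be an even integer. For $x\in\R^2$, put $g_x\coloneqq\exp((x_1Z_1+x_2Z_2)/U)$. For $h\in L^2(X)$, define
\[\GG h(y)\coloneqq\left(\int_{\R^2}|h(yg_x)|^2w_R(x)\,dx\right)^{1/2}.\]
Since $w_R$ is radial, $\GG h$ is again a function on $X$. We have
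\begin{equation}\label{eq:G}
\|\GG h\|_2=\|h\|_2,\qquad\|\nabla\GG h\|_2\ll U^{9/10}\|h\|_2,\qquad\GG(Ah)\le A(\GG h).
\end{equation}
The first relation is the invariance of Haar measure, and the third is Minkowski's inequality. For the second, write $\GG h(z)=\|h\,\mathsf k(z,\cdot)\|_{L^2(\Hb)}$, where $\mathsf k$ is an $L^2$-normalised point-pair invariant that is smooth at scale $R/U$. Then $|\nabla\GG h(z)|\le\|h\,\nabla_z\mathsf k(z,\cdot)\|_2$, and we integrate over $z$.

\begin{proposition}\label{prop:compare}
There is an absolute constant $c_2>0$ with the following property. Let $\Phi=\sum_{j=1}^J\phi_j$, where each $\phi_j$ is a $K$-invariant vector of norm at most $1$ in a constituent with spectral parameter $t_j\in[U,2U]$. Then, uniformly in $\varsigma$,
\[\|\Phi\|_*\ll\|\GG\Phi\|_*+JU^{-c_2}.\]
\end{proposition}

\begin{proof}
Realise the principal series containing $\phi_j$ on $L^2(\T)$, the circle being the boundary of the hyperbolic disc. This gives an intertwining map $\iota_j:L^2(\T)\to L^2(Y)$ of norm at most $1$ with $\iota_j1=\phi_j$. The element $g_x$ sends $1$ to the $(\frac12+it_j)$th power of the Poisson kernel, whose logarithm is $\omega_\theta\cdot x/U+O(|x|^2/U^2)$. Put $r_j\coloneqq t_j/U$. For $|x|\le2R^2$, the image of $1$ is thus $e^{ir_j\omega_\theta\cdot x}+O(R^4/U)$.

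Expand this exponential in the frame $\overline{\psi_{\nu,m}}$. The coefficients are $\Es_{r_j}\psi_{\nu,m}(x)$, and integration by parts shows that they are $O(|m|^{-100})$ for $|m|>20R$. With $v_{j,\nu,m}\coloneqq\iota_j\overline{\psi_{\nu,m}}$, we obtain
\begin{equation}\label{eq:model}
\phi_j(yg_x)=\sum_\nu\sum_{|m|\le20R}v_{j,\nu,m}(y)\,\Es_{r_j}\psi_{\nu,m}(x)+O_{L^2(Y)}(R^4/U).
\end{equation}

Each $v=v_{j,\nu,m}$ has $\|v\|_2\le1$. It also has $\|\nabla v\|_2\ll U$ by \eqref{eq:grad}, since $Z_3$ acts by differentiation on $\T$. Put $\alpha\coloneqq c_0/80$. The set $\{|v|>U^\alpha\}$ has measure at most $U^{-2\alpha}$. By Proposition \ref{prop:weak}, the $L^2$-norm of $v$ on this set is $O(U^{-\beta})$ for an absolute $\beta>0$.

In \eqref{eq:model}, delete the terms with $|v_{j,\nu,m}(y)|>U^\alpha$, and let $u_y(x)$ be the sum over $j$ of the terms that remain. To bound the deleted part, we use the frame property and the standard trace inequality
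\[\int_{|x|\le2R^2}|\Es_ra|^2\,dx\ll R^2\|a\|_2^2.\]
There are $O(R^2)$ pairs $(\nu,m)$. For each $j$, the deleted part therefore has mean square $O(U^{-2\beta})$ over $y\in Y$ and $|x|\le2R^2$.

Consider the probability space of triples $(y,x,x')$ in which $y\in Y$, $x$ is uniform on $|x|\le R^2$, and $x'$ has density $w_R$. The elements $g_xg_{x'}$ and $g_{x+x'}$ are at distance $O(R^4/U^2)$, while $\|\nabla\Phi\|_2\ll JU$. Hence on this space,
\begin{equation}\label{eq:approx}
\big\|\Phi(yg_xg_{x'})-u_y(x+x')\big\|_2\ll J\big(U^{-\beta}+R^4/U\big).
\end{equation}
The first function here has the same distribution as $\Phi$. Its $L^2$-norm in $x'$ is $\GG\Phi(yg_x)$, which has the same distribution as $\GG\Phi$.

Let $H_q(y,x)$ be the $L^q$-norm in $x'$ of $u\coloneqq u_y(x+x')$. If $H_4=h_1+h_2$, then $u=uh_1/H_4+uh_2/H_4$. Since $H_2\le H_4$, this shows that $\|u\|_*\le\|H_4\|_*$. For each $y$, the function $u_y$ is $O(U^\alpha)$ times a function to which Proposition \ref{prop:circles} applies. It follows that
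\[\|u\|_*\le\|H_4\|_*\ll\|H_2\|_*+JU^\alpha R^{-c_0/4}.\]
The last term is $O(JU^{-\alpha})$. By \eqref{eq:approx}, we may replace $\|u\|_*$ by $\|\Phi\|_*$ and $\|H_2\|_*$ by $\|\GG\Phi\|_*$ with an acceptable error.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expansion}}

\begin{proof}
We may assume that $M$ is large. Put
\[\eta\coloneqq\min\left\{\frac1{10},\frac{c_2}{1000}\right\},\qquad C_2\coloneqq\max\left\{40,\frac4{c_2}\right\},\qquad\varsigma\coloneqq M^{-C_2-2}.\]
Let $\mathcal K(T)$ be the supremum of $\|A\rho\|_*$ over all $\rho\in L^2(X)$ with $\|\rho\|_2\le1$ in the spectral subspace $\Delta\le T^2$. The Sobolev inequality gives $\mathcal K(T)\ll\varsigma MT$. In particular,
\begin{equation}\label{eq:base}
\mathcal K(2M^{C_2})\ll M^{-1}.
\end{equation}
We claim that if $T\ge M^{C_2}$ and $M\ge(\log2T)^{2/\eta}$, then
\begin{equation}\label{eq:recursion}
\mathcal K(T)\ll M^{-\eta}+\mathcal K(T^{19/20}).
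\end{equation}

Suppose first that $\|\rho\|_2=1$ and that $\rho$ involves only spectral parameters in $[U,2U)$, where $M^{C_2}\le U\le T$. Let $\Phi$ be the projection of $A\rho$ to the constituents with $|A(\sigma)|\ge M^{-\eta}$, so that $\|A\rho-\Phi\|_2\le M^{-\eta}$. By Lemma \ref{lem:density}, $\Phi$ has $O(U^{c_2/2})$ components, each of norm $O(M)$. Proposition \ref{prop:compare} gives
\[\|A\rho\|_*\ll\|\GG\Phi\|_*+M^{-\eta}+MU^{-c_2/2}\ll\|\GG\Phi\|_*+M^{-\eta}.\]
By \eqref{eq:G}, we have $\GG\Phi\le A(\GG\rho)+\GG(A\rho-\Phi)$, and the last term has $L^2$-norm at most $M^{-\eta}$. Also by \eqref{eq:G}, the part of $\GG\rho$ on which $\sqrt\Delta>U^{19/20}$ has norm $O(U^{-1/20})=O(M^{-2})$. Its image under $A$ has norm $O(M^{-1})$. Hence
\begin{equation}\label{eq:dyadic}
\|A\rho\|_*\ll M^{-\eta}+\mathcal K(T^{19/20}).
\end{equation}

A general $\rho$ is the orthogonal sum of a piece covered by \eqref{eq:base} and of pieces $\rho_U$ of the above type, with $U=2^nM^{C_2}$ for $n\ge0$. Let $\mathsf P_U$ be a smooth cutoff to $\sqrt\Delta\asymp U$ that fixes $A\rho_U$. The Littlewood--Paley inequality on the compact manifold $Y$, a consequence of \cite{SS89}, gives
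\[\Big\|\sum_U\mathsf P_Uh_U\Big\|_q^2\ll\sum_U\|h_U\|_q^2\qquad(q=2,4).\]
Applying this to the two parts of a nearly optimal decomposition of each $A\rho_U$ shows that $\|\sum_UA\rho_U\|_*^2\ll\sum_U\|A\rho_U\|_*^2$. Together with \eqref{eq:dyadic} and $\sum\|\rho_U\|_2^2\le1$, this proves \eqref{eq:recursion}.

After $O(\log\log T)$ iterations of \eqref{eq:recursion} we arrive at \eqref{eq:base}. Each iteration costs a constant factor $C_3$, so that
\begin{equation}\label{eq:K}
\mathcal K(T)\ll(\log T)^CM^{-\eta}\quad\text{whenever }T\ge3\text{ and }M\ge(\log2T)^{2/\eta}.
\end{equation}
The exponent $C$ depends only on the coefficient $C_3$ of $\mathcal K(T^{19/20})$ in \eqref{eq:recursion}, and this may be taken to be absolute. Indeed, the coefficient of $\|\GG\Phi\|_*$ in Proposition \ref{prop:compare} comes from the Euclidean Proposition \ref{prop:circles}. The Littlewood--Paley constant depends only on the local geometry of $Y$, which is that of $G$, once the lowest frequency $M^{C_2}$ is large in terms of $Y$.

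Now let $\rho$ be as in the theorem. If $M\ge T$, then $\|A\rho\|_*\ll\varsigma MT\ll M^{-1}$. If $M<(\log2T^3)^{2/\eta}$, then the trivial bound $\|A\rho\|_2\ll M$ suffices after enlarging $C$. In the remaining case, the part of $\rho$ on which $\sqrt\Delta>T^3$ contributes $O(MT^{-2})=O(M^{-1})$, and \eqref{eq:K} applies to the rest. Thus $\|A\rho\|_*\ll(\log T)^CM^{-\eta}$ in all cases. The theorem follows from \eqref{eq:starE}, provided that $C\ge4C_2+8$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:hol} and \ref{thm:main}}

\begin{proof}
The function $\rho\coloneqq|\varphi|$ is $K$-invariant, and $\|\nabla\rho\|_2\le\|\nabla\varphi\|_2\le T$ by \eqref{eq:grad}. Let $\eta$ and $C$ be as in Theorem \ref{thm:expansion}. To prove \eqref{eq:mass}, we may assume that $\vol(E)$ is small and positive. Put $M\coloneqq\vol(E)^{-1/C}$. Lemma \ref{lem:amp} and Theorem \ref{thm:expansion} give
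\[\|\varphi\|_{L^2(E)}\ll(\log M)\|A\rho\|_{L^2(E)}\ll(\log T)^CM^{-\eta/2}.\]
This is \eqref{eq:mass} with $c\coloneqq\eta/C$ and with $2C$ in place of $C$.

The set $\{|\varphi|\ge2^j\}$ has measure at most $4^{-j}$. Hence
\[\int_X|\varphi|^{2+c}\ll1+(\log T)^{2C}\sum_{j\ge0}2^{jc}4^{-jc}\ll(\log T)^{2C}.\]
The remaining assertions of Theorem \ref{thm:main} follow from this and $\|\varphi\|_2=1$ by H\"older's inequality, after enlarging $C$. Theorem \ref{thm:hol} follows with $p_0\coloneqq2+\min\{c,1/C\}$.
\end{proof}

\section{Extensions and Limitations}\label{sect:last}

\subsection{Arbitrary Vectors}

Theorem \ref{thm:main} concerns vectors of a single weight, since the modulus of such a vector is a function on $X$. For arbitrary vectors, Proposition \ref{prop:weak} and Lemma \ref{lem:GN} give the following weaker statement. For every $\e>0$ there is some $p>2$ such that
\[\|v\|_p\ll_\e\|v\|_{H^1}^{\e(p-2)}\]
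for all unit vectors $v\in H^1(Y)$ in all constituents. In other words, the growth exponent of the $L^p$-norm has derivative zero at $p=2$, uniformly over the whole spectrum.

\subsection{The Modular Surface}

Theorem \ref{thm:expansion} is false for $\SL_2(\Z)\backslash\Hb$. The operator $T_p^2-1$ contains the $p$ translations $z\mapsto z+b/p$, each with coefficient $1/p$. If $A$ is the average of the second kind over all primes in $(M,2M]$, then $A\rho\gg\rho/\log M$ for every nonnegative function $\rho$ of the height alone that is supported in a thin strip above height $1$. Spectrally, the adjoint lift of an Eisenstein series contains the trivial character, which no choice of $\LL$ can balance. Averages of the second kind are needed precisely when most Hecke eigenvalues at small primes are close to zero. An extension of Theorem \ref{thm:hol} to the modular surface would therefore require a separate treatment of the continuous spectrum, and we do not obtain one here.

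\begin{thebibliography}{GMW24}

\bibitem[BB11]{BB11} V. Blomer and F. Brumley, ``On the Ramanujan Conjecture over Number Fields'', \textit{Ann. of Math.} \textbf{174} (2011), 581--605.

\bibitem[BKY13]{BKY13} V. Blomer, R. Khan, and M. Young, ``Distribution of Mass of Holomorphic Cusp Forms'', \textit{Duke Math. J.} \textbf{162} (2013), 2609--2644.

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste, and M.-F. Roy, \textit{Real Algebraic Geometry}, Springer, 1998.

\bibitem[BD15]{BD15} J. Bourgain and C. Demeter, ``The Proof of the $l^2$ Decoupling Conjecture'', \textit{Ann. of Math.} \textbf{182} (2015), 351--389.

\bibitem[BL03]{BL03} J. Bourgain and E. Lindenstrauss, ``Entropy of Quantum Limits'', \textit{Comm. Math. Phys.} \textbf{233} (2003), 153--171.

\bibitem[BrL13]{BrL13} S. Brooks and E. Lindenstrauss, ``Non-localization of Eigenfunctions on Large Regular Graphs'', \textit{Israel J. Math.} \textbf{193} (2013), 1--14.

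\bibitem[Chr22]{Chr22} M. Christ, ``On Implicitly Oscillatory Quadrilinear Integrals'', arXiv:2204.03780.

\bibitem[C\'or82]{Cor82} A. C\'ordoba, ``Geometric Fourier Analysis'', \textit{Ann. Inst. Fourier} \textbf{32} (1982), 215--226.

\bibitem[DK00]{DK00} W. Duke and E. Kowalski, ``A Problem of Linnik for Elliptic Curves and Mean-Value Estimates for Automorphic Representations'', \textit{Invent. Math.} \textbf{139} (2000), 1--39.

\bibitem[Fef73]{Fef73} C. Fefferman, ``A Note on Spherical Summation Multipliers'', \textit{Israel J. Math.} \textbf{15} (1973), 44--52.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, ``A Relation between Automorphic Representations of $\GL(2)$ and $\GL(3)$'', \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{11} (1978), 471--542.

\bibitem[GMO24]{GMO24} L. Guth, D. Maldague, and C. Oh, ``$\ell^2$ Decoupling Theorem for Surfaces in $\R^3$'', arXiv:2403.18431.

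\bibitem[GMW24]{GMW24} L. Guth, D. Maldague, and H. Wang, ``Improved Decoupling for the Parabola'', \textit{J. Eur. Math. Soc.} \textbf{26} (2024), 875--917.

\bibitem[HaH26]{HaH26} X. Han and B. Huang, ``$L^p$-Norms of Holomorphic Cusp Forms'', arXiv:2611.22226.

\bibitem[HoH26]{HoH26} J. Hou and X. Huang, ``$L^q$-Norm Bounds for Arithmetic Eigenfunctions via Microlocal Kakeya--Nikodym Estimate'', arXiv:2602.05697.

\bibitem[HK25]{HK25} P. Humphries and R. Khan, ``$L^p$-Norm Bounds for Automorphic Forms via Spectral Reciprocity'', arXiv:2208.05613.

\bibitem[IS95]{IS95} H. Iwaniec and P. Sarnak, ``$L^\infty$ Norms of Eigenfunctions of Arithmetic Surfaces'', \textit{Ann. of Math.} \textbf{141} (1995), 301--320.

\bibitem[KS24]{KS24} I. Khayutin and R. S. Steiner, ``Theta Functions, Fourth Moments of Eigenforms, and the Sup-Norm Problem I'', \textit{Compos. Math.} \textbf{160} (2024), 2916--2969.

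\bibitem[Ki23]{Ki23} H. Ki, ``$L^4$-Norms and Sign Changes of Maass Forms'', arXiv:2302.02625.

\bibitem[Mar16]{Mar16} S. Marshall, ``Geodesic Restrictions of Arithmetic Eigenfunctions'', \textit{Duke Math. J.} \textbf{165} (2016), 463--508.

\bibitem[NV21]{NV21} P. D. Nelson and A. Venkatesh, ``The Orbit Method and Analysis of Automorphic Forms'', \textit{Acta Math.} \textbf{226} (2021), 1--209.

\bibitem[Ram00]{Ram00} D. Ramakrishnan, ``Modularity of the Rankin--Selberg $L$-Series, and Multiplicity One for $\SL(2)$'', \textit{Ann. of Math.} \textbf{152} (2000), 45--111.

\bibitem[Sar03]{Sar03} P. Sarnak, ``Spectra of Hyperbolic Surfaces'', \textit{Bull. Amer. Math. Soc.} \textbf{40} (2003), 441--478.

\bibitem[SS89]{SS89} A. Seeger and C. D. Sogge, ``On the Boundedness of Functions of (Pseudo-)Differential Operators on Compact Manifolds'', \textit{Duke Math. J.} \textbf{59} (1989), 709--736.

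\bibitem[Sog88]{Sog88} C. D. Sogge, ``Concerning the $L^p$ Norm of Spectral Clusters for Second-Order Elliptic Operators on Compact Manifolds'', \textit{J. Funct. Anal.} \textbf{77} (1988), 123--138.

\bibitem[TZ21]{TZ21} J. Thorner and A. Zaman, ``An Unconditional $\GL_n$ Large Sieve'', \textit{Adv. Math.} \textbf{378} (2021), 107529.

\bibitem[Zen23]{Zen23} P. Zenz, ``Sharp Bound for the Fourth Moment of Holomorphic Hecke Cusp Forms'', \textit{Int. Math. Res. Not.} \textbf{2023}:16, 13562--13600.

\bibitem[Zhu26]{Zhu26} Zhu, ``The Random Wave Conjecture for the Fourth Moment of Hecke--Maass Forms'', arXiv:2612.39693.

\end{thebibliography}
\end{document}
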